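\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\quad\mbox{$\Box$}\par\medskip}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1} }
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{Ramsey numbers of tightly connected clique matchings and powers of cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gy\'arf\'as and S\'ark\"ozy found the Ramsey number of a connected triangle matching as a step towards that of the square of a cycle. We treat cliques of every order under a stronger notion of connectivity: the Ramsey number of $n$ disjoint, tightly connected copies of $K_r$ is $r^2n+O_r(1)$. More strongly, $R(C_n^k,C_n^k)=(k+1)n+O_k(1)$ for every $k\ge2$, with no divisibility condition on $n$. The additive term is exponential in $k$. For $k=2$ and large $n$ we obtain the exact value, which is $3n-2$, $3n-1$ or $3n+1$ according as $n\equiv0,1$ or $2\pmod 3$. We also show that $n$-vertex graphs $H$ of bounded degree and sublinear bandwidth satisfy $R(H,H)\le(\chi(H)+o(1))n$.
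\end{abstract}

\section{Introduction}

For graphs or families of graphs $G_1,G_2$, let $R(G_1,G_2)$ be the least $N$ such that every red-blue coloring of the edges of $K_N$ has a red $G_1$ or a blue $G_2$, and let $R(G)=R(G,G)$. We write $nG$ for $n$ disjoint copies of $G$, and $P_n^k$, $C_n^k$ for the $k$th powers of the path and the cycle on $n$ vertices. The bandwidth of an $n$-vertex graph is the least $k$ for which it is a subgraph of $P_n^k$. Put
$$\rho_k=R(K_{\lfloor k/2\rfloor+1},K_{\lceil k/2\rceil+1}).$$

Burr, Erd\H os and Spencer \cite{BES} proved $R(nK_3)=5n$ for $n\ge 2$. Gy\'arf\'as and S\'ark\"ozy \cite{GS} showed that the answer becomes $7n-2$ if the triangles must lie in one monochromatic component. Roberts \cite{Ro} extended this to $K_r$, obtaining $(r^2-r+1)n-r+1$ for $r\ge4$ and $n\ge R(K_r)$; see also \cite{KV}.

For embedding powers of cycles one needs a stronger kind of connectivity, discussed in \cite{Ro}. Two copies of $K_r$ are {\em tightly connected} if they are linked by a sequence of copies of $K_r$ in which consecutive ones share $r-1$ vertices. Let $tc(nK_r)$ be the family of graphs containing $n$ disjoint, pairwise tightly connected copies of $K_r$. Allen, Brightwell and Skokan \cite{ABS} gave the lower bound $r^2n-2r+2$ for its Ramsey number, and an upper bound about twice as large. The case $r=3$ was settled for large $n$ by Allen, Mergoni Cecchelli, Roberts and Skokan \cite{AMRS}. We close the gap, up to an additive constant, for every $r$.

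\begin{theorem}\label{match}
For $r\ge3$ and $n\ge n_0(r)$,
$$r^2n-2r+1+\rho_{r-1}\le R(tc(nK_r))\le r^2n+r^4R(K_{r-1}).$$
\end{theorem}

The lower bound uses colorings of a kind introduced in \cite{ABS}. A {\em pattern} consists of disjoint sets $A_1,\dots,A_p,B_1,\dots,B_q,C$ with the following prescribed colors.
\begin{itemize}
\item Edges inside each $A_i$ are red. Edges from $A_i$ to the other $A_{i'}$ and to $C$ are blue.
\item Edges inside each $B_j$ are blue. Edges from $B_j$ to the other $B_{j'}$ and to $C$ are red.
\item Each pair $(A_i,B_j)$ is entirely red or entirely blue.
\end{itemize}
Nothing is prescribed inside $C$. Let $d_i$ be the number of sets $B_j$ red to $A_i$, and $e_j$ the number of sets $A_i$ blue to $B_j$. Then $\sum d_i+\sum e_j=pq$.

Let $k=r-1$, $d=\lfloor k/2\rfloor$ and $e=\lceil k/2\rceil$. Take $p=q=k$ and make $(A_i,B_j)$ red when $j-i\in\{0,\dots,d-1\}$ modulo $k$, so that all $d_i=d$ and all $e_j=e$. Let $|A_i|=(r-d)n-1$, $|B_j|=(r-e)n-1$ and $|C|=n-1$. Add a set $Z$ of $\rho_k-1$ vertices with no red $K_{d+1}$ and no blue $K_{e+1}$, joined in red to every $A_i$ and in blue to every $B_j$. Color the remaining edges arbitrarily. (A single such vertex is used in \cite{AMRS}, and a Ramsey-colored extra set in \cite{BES}.) There are $r^2n-2r+\rho_k$ vertices in all.

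A red $K_r$ meeting $A_i$ has at least $r-d\ge2$ vertices in $A_i$. Hence the same holds for every red $K_r$ tightly connected to it, and at most $n-1$ of these are disjoint. A red $K_r$ missing all the $A_i$ must meet $C$, so at most $n-1$ of those are disjoint. The same argument applies to blue, and the lower bound follows.

The motivating problem of \cite{GS} was to find $R(C_n^2)$; that paper obtained $(7/3+o(1))n$ when a bounded number of short diagonals may be omitted. For general $k$, the upper bounds of \cite{ABS} on $R(P_n^k)$ and $R(C_n^k)$ exceed $(2k+2)n$. Since $P_{rn}^{r-1}\in tc(nK_r)$, the upper bound in Theorem \ref{match} follows from the next result, whose lower bound comes from the construction above.

\begin{theorem}\label{cyc}
For $k\ge2$ and $n\ge n_0(k)$,
$$(k+1)n+\rho_k-(k+2)^2\le R(P_n^k)\le R(C_n^k)\le(k+1)n+(k+1)^4R(K_k).$$
\end{theorem}

It was suspected in \cite{ABS} that $R(P_n^k)=(k+1)n-2k$ when $k+1$ divides $n$. Theorem \ref{cyc} confirms the linear term. It also shows that the additive term is $2^{\Theta(k)}$, because $\rho_k\ge2^{k/4}$ and $R(K_k)\le4^k$. We do not determine this term exactly for $k\ge3$. For squares we do.

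\begin{theorem}\label{square}
For all sufficiently large $n$,
$$R(C_n^2)=\begin{cases}3n-2&\mbox{if }n\equiv0\pmod3,\\ 3n-1&\mbox{if }n\equiv1\pmod3,\\ 3n+1&\mbox{if }n\equiv2\pmod3.\end{cases}$$
\end{theorem}

For the lower bound write $n=3h+\ell$ with $0\le\ell\le2$. Take the pattern with $p=q=2$ in which $(A_i,B_j)$ is red exactly when $i=j$. Let $|A_i|=|B_j|=n-h-1$ and $|C|=n-2h-1$. Add a set $Z$, red to $A_1\cup A_2$ and blue to $B_1\cup B_2$, with $|Z|=2$ if $\ell=0$ and $|Z|=1$ otherwise. Color the other edges arbitrarily. The number of vertices is one less than the stated value.

By symmetry it suffices to rule out a red copy $H$ of $C_n^2$. Note that $H$ has independence number $h$. If $H$ misses $A_1\cup A_2$, then $H-C$ is bipartite, so $n\le2h+|C|=n-1$, which is false. Suppose then that $H$ meets $A_i$. The triangles of $H$ form a cyclic chain in which consecutive triangles share an edge. At most one of these shared edges lies in $Z$, and the others still link all the triangles. If a red triangle meets $A_i$, so does each of its edges not inside $Z$. Hence all triangles of $H$ meet $A_i$, and $V(H)\subseteq A_i\cup B_i\cup Z$. So $H$ has $h+1$ vertices in $B_i\cup Z$. For $\ell\ge1$ they are independent, which is impossible. For $\ell=0$ they span at most one edge, so all but one of the gaps between them along the cycle have length at least $3$. This gives $n\ge3h+1$, again a contradiction.

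Our results conflict with two statements in the literature. First, \cite{AMRS} states $R(C_{3h}^2)=9h-3$. The coloring just given has $9h-3$ vertices, so that value has to be raised by one. This does not affect the results of \cite{AMRS} on paths, since a path can cross the edge in $Z$ without having to return. Second, for $n=(k+1)h+\ell$ with $1\le\ell\le k$, the arXiv version of \cite{ABS} proposes a coloring on about $(k+2)n$ vertices, with $k+1$ sets $A_i$ of size $kh+\ell-1$ and $k+1$ sets $B_j$ of size $2h+\ell-1$. In any pattern with $p=q=k+1$, however, some $d_i\ge2$ or some $e_j\ge k$. With these sizes either alternative yields a monochromatic $C_n^k$ (see (a) in Section \ref{exact}).

Our method also applies to general graphs of small bandwidth.

\begin{theorem}\label{bw}
For every $\Delta$ and $\gamma>0$ there are $\beta>0$ and $n_0$ such that every graph $H$ with $n\ge n_0$ vertices, maximum degree at most $\Delta$ and bandwidth at most $\beta n$ satisfies $R(H)\le(\chi(H)+\gamma)n$.
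\end{theorem}

In \cite{ABS} the bound $(2\chi(H)+4)n$ is proved and the question of a bound $(\chi(H)+O(1))n$ is raised. The case of three equal color classes is in \cite{AMRS}. Powers of paths show that the coefficient $\chi(H)$ cannot be lowered in general.

We follow \L uczak's connected matching method \cite{L}. The grouping of monochromatic pieces into classes comes from \cite{ABS,AMRS}. The main new step is an averaging inequality, (\ref{main}) below, in which every pair consisting of a large red class and a large blue class saves one unit. We use the following theorem of Hajnal and Szemer\'edi \cite{HSz}.

\begin{lemma}\label{hs}
The vertices of a graph with maximum degree less than $t$ can be partitioned into $t$ independent sets whose sizes differ by at most one.
\end{lemma}

Section \ref{loops} solves a fractional problem for perturbed colorings and describes its extremal cases. Section \ref{reg} transfers this to complete graphs and proves Theorem \ref{bw}. The upper bounds in Theorems \ref{cyc} and \ref{square} are proved in Section \ref{exact}.

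\section{Perturbed colorings with loops}\label{loops}

Fix $r\ge2$. In a {\em looped coloring} every vertex has one loop, red or blue. Every pair of distinct vertices is red, blue, both, or {\em white} (neither).

A {\em red $s$-clique} is a multiset of $s$ vertices, any two of which are joined in red; thus only vertices with a red loop may be repeated. Two red $r$-cliques are {\em adjacent} if they have $r-1$ members in common, counted with multiplicity. This relation splits the red $r$-cliques into {\em components}. A component is {\em rich} if one of its cliques extends to a red $(r+1)$-clique. For a component $\mathcal K$, let $\nu(\mathcal K)$ be the largest total of nonnegative weights on its cliques that puts load at most $1$ on each vertex. Here a clique containing $x$ exactly $j$ times contributes $j$ times its weight to the load of $x$. All definitions and claims have counterparts with the colors exchanged.

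If $x$ has a red loop, then any red $r$-clique containing $x$ can be changed, one member at a time, into the clique $x^r$ consisting of $r$ copies of $x$. So all such cliques lie in one rich component.

Call a pattern {\em critical} if all $d_i,e_j\le r-2$ and either $p=q=r-1$ ({\em type I}), or $p=r$, $q\le r$ and $C=\emptyset$ ({\em type II}).

\begin{lemma}\label{stab}
Let $\kappa\ge r^2$. Consider a sequence of looped colorings and integers $t\to\infty$, where the coloring has $(\kappa+o(1))t$ vertices, each in $o(t)$ white pairs. Suppose that $\nu(\mathcal K)<t$ for every rich component of either color. Then $\kappa=r^2$.

Moreover, along a subsequence and possibly after exchanging the colors, all but $o(t)$ vertices can be divided into the sets of a fixed critical pattern so that
$$|A_i|=(r-d_i+o(1))t,\qquad |B_j|=(r-e_j+o(1))t,$$
$|C|=(1+o(1))t$ in type I, and only $o(t^2)$ pairs carry the color opposite to the prescribed one.
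\end{lemma}

\head{Proof.} We pass to subsequences whenever needed for a limit to exist. Let $D=o(t)$ bound the white degrees. Write $\deg_R(x,X)$ and $\deg_B(x,X)$ for the numbers of red and blue neighbors of $x$ in $X$.

Let $A$ and $B$ be the sets of vertices with red and blue loops. The {\em red classes} are the connected components of the red graph on $A$. A pair meeting two red classes is not red, so it is blue or white. All red $r$-cliques meeting a given red class lie in one rich component, since $x^r$ and $y^r$ are linked whenever $xy$ is a red pair in $A$. A blue clique in $A$ is {\em crossing} if its vertices lie in distinct red classes. For $X\subseteq A$ put
$$\sigma(X)=\sum_Y\min(1,|X\cap Y|/t),$$
where $Y$ runs over the red classes.

\head{Claim 1.} {\em Let $X\subseteq A$.

(i) There are $t$ disjoint crossing cliques in $X$, possibly empty, whose sizes differ by at most one and which cover $(\sigma(X)-o(1))t$ vertices.

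(ii) Fix $s\ge1$ and $0<c\le1$, and suppose $\sigma(X)\ge s-1+c$. For large $t$, every crossing clique in $X$ with fewer than $s$ vertices extends to a crossing $s$-clique in $X$. Any two crossing $s$-cliques in $X$ are linked by a chain of such cliques, consecutive ones sharing $s-1$ vertices.}

\medskip
For (i), keep $\min(t-D,|X\cap Y|)$ vertices of $X$ from each class $Y$. Only boundedly many classes have more than $t-D$ vertices, so we keep $(\sigma(X)-o(1))t$ vertices. Apply Lemma \ref{hs} to the graph of pairs that are white or lie within a class.

For (ii), restricting $X$ to the blue neighbors of a vertex $x$ outside the class of $x$ decreases $\sigma$ by at most $1+D/t$. This gives the extension property. The linking statement is trivial for $s=1$. For $s\ge2$, induction shows that the crossing $s$-cliques through any fixed vertex are linked. Every crossing edge lies in such a clique, so it remains to see that the crossing edges form a connected graph on $X$. Since $\sigma(X)\ge1+c$, we can split $X$ along classes into two sets of size at least $ct/2$. Every vertex is blue to all but $D$ vertices of the opposite set, which proves the claim.

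\medskip
Order the red classes by decreasing size. Let $A_1,\dots,A_p$ be those for which $a_i=\lim|A_i|/t$ exceeds $1$. Let $U$ be the union of the others, and $u=\lim|U|/t$. Define $B_1,\dots,B_q$, $b_j$, $W$ and $v=\lim|W|/t$ in the same way from the blue classes. Then $\sigma(X)=|X|/t-o(1)$ uniformly for $X\subseteq U$, and $\sigma(A)\to p+u$.

If $p+u>r-1$, then by Claim 1 the crossing blue $r$-cliques lie in a single component, which we call $\mathcal A$. If $p+u>r$, then $\mathcal A$ is rich and $\nu(\mathcal A)\ge t$. Hence
$$p+u\le r,\qquad q+v\le r.$$

For $x\in A_i$, let $\pi(x)t$ be the largest number of vertices covered by $t$ disjoint red cliques, each of size at most $r$, in the red neighborhood of $x$ in $B$.

\head{Claim 2.} $|A_i|/t<r-\avg_{x\in A_i}\pi(x)$.

\medskip
For each $x\in A_i$ take $t$ cliques attaining $\pi(x)$, and fill each up to size $r$ with copies of $x$. Every resulting clique contains $x$ or is adjacent to one that does. So they all lie in the rich component determined by $A_i$, and in particular $\pi(x)<r$. Give each clique belonging to $x$ the weight $\lambda_x/t$, where $0\le\lambda_x\le1/(r-\pi(x))$. The load on $x$ is at most $1$, the load on a vertex of $B$ is at most $\sum\lambda_x/t$, and the total weight is $\sum\lambda_x$. Therefore $\sum\lambda_x=t$ is impossible, that is,
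$$\sum_{x\in A_i}\frac1{r-\pi(x)}<t.$$
The claim follows from the inequality between the arithmetic and harmonic means.

\medskip
By Claim 1(i) and $q+v\le r$, we have, uniformly in $x$,
$$\pi(x)\ge\sum_j\min(1,\deg_R(x,B_j)/t)+\deg_R(x,W)/t-o(1).$$
Define
$$\alpha_{ij}=\lim\avg_{x\in A_i}\min(1,\deg_R(x,B_j)/t),\qquad
\alpha'_{ij}=\lim\avg_{y\in B_j}\min(1,\deg_B(y,A_i)/t).$$
Claim 2 now gives
\begin{equation}\label{ai}
a_i\le r-\sum_j\alpha_{ij}-\lim\frac1t\sum_{y\in W}\frac{\deg_R(y,A_i)}{|A_i|},
\end{equation}
and there is a corresponding inequality for each $b_j$.

If $b>1$ and $0\le\xi\le1$, then $\min(1,b\xi)\ge\xi$, with equality only for $\xi\in\{0,1\}$. So $\alpha_{ij}$ and $\alpha'_{ij}$ are at least the limiting red and blue densities of $(A_i,B_j)$, and $\alpha_{ij}+\alpha'_{ij}\ge1$. Suppose equality holds. Then only $o(t^2)$ of these pairs have both colors, and almost every vertex on either side sends essentially one color to the other side. If vertices of both kinds made up positive proportions of $A_i$, almost every vertex of $B_j$ would send both colors in positive proportions. Hence equality forces $(A_i,B_j)$ to be monochromatic apart from $o(t^2)$ pairs.

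For $y\in W$ let $f(y)=\sum_i\deg_R(y,A_i)/|A_i|$, and put $f_W=\lim\frac1t\sum_{y\in W}f(y)$. Define $f_U$ symmetrically. Add the inequalities (\ref{ai}) and their counterparts, using $\sum a_i+\sum b_j=\kappa-u-v$. We obtain
\begin{equation}\label{main}
(r-p)(r-q)+f_U+f_W+E=u+v,
\end{equation}
where $E$ is a sum of nonnegative terms: $\kappa-r^2$, the numbers $\alpha_{ij}+\alpha'_{ij}-1$, and the slacks in the $p+q$ inequalities.

\head{Claim 3.} {\em If $p+u=r$, then only $o(t)$ vertices $y\in W$ satisfy}
$$p-f(y)+\deg_B(y,U)/t\ge r-2+1/4.$$

The left side is at most $\sigma(X)+o(1)$, where $X$ is the blue neighborhood of $y$ in $A$. By Claim 1(ii), such a vertex $y$ is blue to a crossing $(r-1)$-clique, and that clique extends to a crossing $r$-clique. Thus $y^r\in\mathcal A$ and $\mathcal A$ is rich. By Claim 1(i) there are $(1-o(1))t$ disjoint cliques of $\mathcal A$ inside $A$. If there were $\Omega(t)$ such vertices $y$, adding weight $1/r$ on each $y^r$ would give $\nu(\mathcal A)>t$. This proves the claim.

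\medskip
By symmetry assume $p\ge q$.

\head{Case 1.} $p=r$. Then $u=0$. By Claim 3, all but $o(t)$ vertices $y\in W$ have $f(y)>7/4$, so $f_W\ge7v/4$. Now (\ref{main}) gives $v=0$ and $E=f_U=f_W=0$.

\head{Case 2.} $p\le r-2$. Then $(r-p)(r-q)\ge(r-p)+(r-q)\ge u+v$. So (\ref{main}) forces $p=q=r-2$, $u=v=2$ and $f_U=f_W=0$. By symmetry we may assume that a proportion at least $1/2-o(1)$ of the pairs between $U$ and $W$ are blue. Then $\Omega(t)$ vertices $y\in W$ have $\deg_B(y,U)\ge t/2$ and $f(y)=o(1)$, contrary to Claim 3.

\head{Case 3.} $p=r-1$. Here $u\le1$. We first show that
\begin{equation}\label{greedy}
u+\frac{v-f_W}{\max(1,v)}\le1\qquad\mbox{if }u>0.
\end{equation}
Put $\omega(y)=\max(0,1-f(y))$ for $y\in W$. Then $y$ has at least $\omega(y)t-D$ blue neighbors in every $A_i$. Go through $W$ in increasing order of $\omega$. Whenever possible, select a blue clique consisting of the current vertex and one unused vertex of each $A_i$. Let $g$ be the number of cliques selected, and $g_0$ the number selected before the last failure ($g_0=0$ if there is none). Every vertex up to the last failure has $\omega(y)t\le g_0+rD$, and every later vertex succeeds. Hence
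$$(v-f_W-o(1))t\le\sum_{y\in W}\omega(y)\le|W|\frac{g_0+rD}{t}+g-g_0\le\max(1,v)g+o(t).$$
Continue the selection with the vertices of $U$. Since all $a_i>1$, there is no failure while fewer than $t$ cliques have been selected. As $u>0$, each selected clique is crossing or adjacent to a crossing $r$-clique, so it lies in $\mathcal A$. If (\ref{greedy}) fails, we reach $t$ disjoint cliques, and $g>0$. The latter makes $\mathcal A$ rich, because the vertices of $W$ have blue loops. This contradiction proves (\ref{greedy}).

Put $s=r-q$. Then $v\le s$, and (\ref{main}) reads $s+f_U+f_W+E=u+v$.

Suppose $s\ge2$. If $u>0$, the left side of (\ref{greedy}) is at least $u+(s-u)/s>1$, a contradiction. If $u=0$, then $v=s$ and $f_W=0$. So more than $t$ vertices of $W$ are blue to all but $o(t)$ vertices of every $A_i$. Any two of them are blue to a common crossing $(r-1)$-clique. Hence all blue $r$-cliques through these vertices lie in one rich component. We can greedily find $t$ disjoint such cliques, again a contradiction.

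Thus $s=1$ and $p=q=r-1$. If $uv=0$, then $u+v\le1$, and (\ref{main}) gives $u+v=1$ and $E=f_U=f_W=0$. If $uv>0$, then (\ref{greedy}) gives $u+v\le1+f_W$, so $E=f_U=0$. By symmetry $f_W=0$, and again $u+v=1$.

\medskip
In both surviving cases $E=f_U=f_W=0$. Hence $\kappa=r^2$, every pair $(A_i,B_j)$ is almost monochromatic, and (\ref{ai}) and its counterpart become $a_i=r-d_i$ and $b_j=r-e_j$. As $a_i,b_j>1$, we have $d_i,e_j\le r-2$. In Case 1 discard $U\cup W$, and in Case 3 put $C=U\cup W$. Since $f_U=f_W=0$, almost all pairs from $C$ to the other sets have only the prescribed color.

It remains to check the pairs inside the sets. Suppose $B_j$ spans $\Omega(t^2)$ red pairs. Then it contains a red matching $M$ of size $\lfloor ct\rfloor$ for some fixed $0<c<1/2$. If $q=r$, an edge of $M$ extends to a red $(r+1)$-clique using one vertex from each other $B_{j'}$. So the component of the crossing red $r$-cliques is rich and has $\nu\ge t$, which is impossible.

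If $q<r$, choose $A_i$ red to $B_j$; it exists because $e_j\le r-2<p$. Almost every $x\in A_i$ is red to all but $o(t)$ vertices of each of the $d_i$ sets that are red to $A_i$. In its red neighborhood we greedily find $t$ disjoint red cliques, each meeting all these sets, such that $(c-o(1))t$ of them contain an edge of $M$. Thus $\pi(x)\ge d_i+c-o(1)$, and Claim 2 contradicts $a_i=r-d_i$.

The same two arguments apply to blue pairs in $A_i$, since either $p=r$ or $d_i\le r-2<q$. \qed

\section{Proof of Theorem \ref{bw}; applying the Regularity Lemma}\label{reg}

For vertex sets $X,Y$, not necessarily disjoint, the density $d(X,Y)$ is the proportion of pairs in $X\times Y$ that are edges. The pair $(X,Y)$ is {\em $\eps$-regular} if $|d(X',Y')-d(X,Y)|\le\eps$ for all $X'\subseteq X$ and $Y'\subseteq Y$ with $|X'|\ge\eps|X|$ and $|Y'|\ge\eps|Y|$. We need the following form of Szemer\'edi's lemma, from Conlon, Fox and Wigderson \cite[Lemma 2.1]{CFW}.

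\begin{lemma}\label{sz}
For every $\eps>0$ and $m_0$ there is an $M$ such that every sufficiently large graph has a vertex partition $V_1,\dots,V_m$ with the following properties: $m_0\le m\le M$; the sizes of the parts differ by at most one; every pair $(V_x,V_x)$ is $\eps$-regular; and for every $x$, at most $\eps m$ of the pairs $(V_x,V_y)$ are not $\eps$-regular.
\end{lemma}

Apply this to the red graph of a coloring of $K_N$. For large $N$, the regular pairs are $2\eps$-regular in blue. Given $\eta>0$, define the {\em reduced coloring} on $\{1,\dots,m\}$ as follows. The loop at $x$ gets the majority color of $V_x$. A pair $xy$ is white if $(V_x,V_y)$ is irregular. Otherwise it gets every color having density at least $\eta$ in $(V_x,V_y)$.

The next lemma is of a standard type; compare \cite{BST}.

\begin{lemma}\label{emb}
Let $r\ge2$, $\Delta\ge2r$ and $0<\eta<1/12$. For every sufficiently small $\eps$ and every $M$ there is a $\beta>0$ such that the following holds for large $N$. Suppose that the reduced coloring has $m\le M$ vertices and a rich red component $\mathcal K$ with $\nu(\mathcal K)\ge t$, and that
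$$N/(2r)\le n\le(1-3\eta)rtN/m.$$
Then there is a red copy of $C_n^{r-1}$, and of every $n$-vertex graph with chromatic number at most $r$, maximum degree at most $\Delta$ and bandwidth at most $\beta N$.
\end{lemma}

\head{Proof.} Let $H$ be the graph to be embedded. We first find a homomorphism $\phi$ from $H$ to the red reduced graph, loops included, with $|\phi^{-1}(x)|\le(1-\eta)|V_x|$ for all $x$.

Let $\Gamma$ be the graph whose vertices are the orderings of cliques of $\mathcal K$, two being joined if they differ in one position. Fix a red $(r+1)$-clique $y_0,\dots,y_r$ with $K_0=(y_1,\dots,y_r)\in V(\Gamma)$. Using the spare member, we can interchange any two entries of an ordering of $K_0$ in at most three steps. Hence $\Gamma$ is connected. It has at most $m^r$ vertices.

If $H=C_n^{r-1}$, let $\ell$ be the remainder of $n$ modulo $r$, and set aside $\ell(r+1)+r$ consecutive vertices. Map them to $\ell$ repetitions of $y_1,\dots,y_r,y_0$, followed by $y_1,\dots,y_r$. What remains is a power of a path with order divisible by $r$; color it periodically with $1,\dots,r$. For any other $H$, take a proper $r$-coloring and an ordering that witnesses the bandwidth.

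Cut the ordered vertices into $T$ nearly equal segments, and cut these into intervals of length between $\beta N$ and $2\beta N$. Here $T$ is large in terms of $M$ and $\eta$, and $\beta$ is small in terms of $T$. Fix a weighting of $\mathcal K$ with total weight $t$ and loads at most $1$. For each segment independently, choose a clique with probability proportional to its weight, and order it uniformly at random. Assign it to all intervals of the segment except the first and last $m^r$. On those, walk in $\Gamma$ from $K_0$ to the chosen clique and back, pausing if necessary.

Map a vertex of color $c$ to the $c$th entry of the clique of its interval. Edges of $H$ between these vertices join equal or consecutive intervals, whose cliques differ in at most one position. So edges go to red pairs or red loops. The edges at the vertices set aside do too, since the first and last intervals use $K_0$.

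A given entry of a random clique equals $x$ with probability at most $1/(rt)$. So, apart from the walks and the vertices set aside, the number of vertices mapped to $x$ has mean at most $(1-3\eta)N/m$ and variance at most $4N^2/T$. By Chebyshev's inequality, some outcome makes all these numbers at most $(1-2\eta)N/m$. The other vertices number at most $4TM^r\beta N+O(1)<\eta N/(2m)$. This gives $\phi$.

Now embed $H$ greedily, in an order of bandwidth at most $\beta N$. When $z$ or a neighbor of $z$ is first about to be embedded, let $Q(z)$ be the set of unused vertices of $V_{\phi(z)}$. Whenever a neighbor of $z$ is embedded, intersect $Q(z)$ with the red neighborhood of its image. We require that at least an $\eta/2$ fraction of $Q(z)$ survives each time, so that always $|Q(z)|\ge\eta(\eta/2)^\Delta|V_{\phi(z)}|$. When $z$ is reached, at most $\beta N$ vertices of $Q(z)$ have been used. By regularity, at most $2\Delta\eps|V_{\phi(z)}|$ others violate the requirement for some unembedded neighbor of $z$. For small $\eps$ and $\beta$ a choice remains. \qed

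\head{Proof of Theorem \ref{bw}.} We may assume $\gamma\le1$ and fix $r=\chi(H)$, where $2\le r\le\Delta+1$. Color $K_N$ with $N=\lfloor(r+\gamma)n\rfloor$, and take $\eta$ small in terms of $r$ and $\gamma$. Let $\kappa=r^2+r\gamma/2$ and $t=\lfloor m/\kappa\rfloor$. If $\eps$ and $1/m_0$ are small enough, the reduced coloring has a rich component with $\nu\ge t$. Indeed, otherwise a sequence of counterexamples would contradict Lemma \ref{stab}, as $\kappa>r^2$. Since $n\le(1-3\eta)rtN/m$, Lemma \ref{emb} gives a monochromatic $H$. \qed

\section{The proof of Theorems \ref{cyc} and \ref{square}}\label{exact}

Fix $k\ge2$ and $r=k+1$. Write $n=rh+\ell$ with $0\le\ell\le k$. Suppose that for infinitely many $n$ there is a coloring of $K_N$, with $N=rn+O(1)$, that has no monochromatic $C_n^k$. We shall bound $N$ from above.

Let $\eta$, $\eps$ and $1/m_0$ tend to $0$ slowly enough with $n$ for Lemma \ref{emb} to apply, and put $t=\lceil(1+4\eta)m/r^2\rceil$. Then every rich component of the reduced coloring has $\nu<t$, so Lemma \ref{stab} applies with $\kappa=r^2$. Pass to its subsequence and replace reduced vertices by their parts. Only $o(n^2)$ edges of $K_N$ then violate the pattern. Remove the $o(n)$ vertices that lie in too many of these edges.

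We obtain a partition of $V(K_N)$ into the sets of a fixed critical pattern and a set $Z$ with $|Z|=o(n)$. Every vertex outside $Z$ lies in $o(n)$ edges violating the pattern, and
$$|A_i|=(r-d_i+o(1))h,\qquad|B_j|=(r-e_j+o(1))h.$$
In type I also $|C|=(1+o(1))h$. Note that all $A_i$ and $B_j$ have at least $(2-o(1))h$ vertices.

All our embeddings come from the next lemma, or from its blue counterpart. Its proof is a switching argument in the manner of Sauer and Spencer \cite{SS}.

\begin{lemma}\label{fill}
Let $H=C_n^k$, let $S\subseteq V(H)$ with $|S|=o(n)$, and let $\psi$ be a red embedding of $H[S]$. Assign to each $x\notin S$ a set $\phi(x)$ of the pattern. Suppose that
\begin{itemize}
\item for every edge $xy$ of $H-S$, the color prescribed for $(\phi(x),\phi(y))$ is red;
\item each set $X$ is assigned to at most $|X\setminus\psi(S)|$ vertices;
\item for each $x\notin S$, the images of its neighbors in $S$ have at least $cn$ common red neighbors in $\phi(x)$, where $c>0$ is fixed.
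\end{itemize}
Then for large $n$ there is a red copy of $H$.
\end{lemma}

\head{Proof.} First embed greedily the $o(n)$ vertices outside $S$ that have a neighbor in $S$. Each has $cn$ candidates, of which only $o(n)$ are excluded by earlier choices. Call these vertices and those of $S$ {\em fixed}. Extend $\psi$ to an injection with $\psi(x)\in\phi(x)$ for $x\notin S$, having as few blue edges as possible.

Suppose there is a blue edge. It has an end $x$ that is not fixed. Choose $w\in\phi(x)$, not the image of $x$, of a neighbor of $x$ or of a fixed vertex, such that $w$ is red to the images of all neighbors of $x$. If $w=\psi(x')$, require also that $\psi(x)$ is red to the images of all neighbors of $x'$. No neighbor of $x$ or $x'$ is in $S$, and $H$ has bounded degree, so each condition excludes only $o(n)$ choices of $w$. Move $x$ to $w$, and move $x'$, if it exists, to the old image of $x$. The number of blue edges decreases, a contradiction. \qed

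We now distribute $Z$. Say that $z\in Z$ {\em sees} a set $X$ in a color if it sends at least $|X|/(4k)$ edges of that color to $X$. Put
$$I(z)=\{i: z\mbox{ does not see }A_i\mbox{ in blue}\},\quad
J(z)=\{j: z\mbox{ does not see }B_j\mbox{ in red}\}.$$
Say that $z$ {\em fits} $A_i$ if it sees in red both $A_i$ and every $B_j$ that is red to $A_i$. Fitting $B_j$ is defined symmetrically. Add every vertex that fits some set to one such set. Add every other vertex with $I(z)=J(z)=\emptyset$ to $C$. Call the enlarged sets $A_i^+$, $B_j^+$ and $C^+$, and let $Z_0$ be the rest of $Z$.

Let $z\in Z_0$. If $i\in I(z)$, then $z$ sees $A_i$ in red but does not fit it. So $(A_i,B_j)$ is red for some $j\in J(z)$. Likewise, for every $j\in J(z)$ the pair $(A_i,B_j)$ is blue for some $i\in I(z)$. Since $I(z)$ and $J(z)$ are not both empty, it follows that
\begin{equation}\label{two}
|I(z)|\ge2\quad\mbox{and}\quad|J(z)|\ge2\qquad\mbox{for all }z\in Z_0.
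\end{equation}

Call vertices of $C_n^k$ {\em far apart} if their distance along the cycle exceeds $2k$. Cut the cycle into $h$ blocks of consecutive vertices: $\ell$ long blocks with $r+1$ vertices, far apart from each other, and $h-\ell$ blocks with $r$ vertices. For $1\le s\le r$ let $L_s$ be the set of $s$th vertices of the blocks, and let $L_0$ be the set of last vertices of the long blocks. Each $L_s$ is independent, and $L_r\cup L_0$ induces a matching with $\ell$ edges.

\head{(a)} {\em $|A_i^+|\le n-d_ih-1$ and $|B_j^+|\le n-e_jh-1$.}

Suppose $|A_i^+|\ge n-d_ih$. Assign $L_1,\dots,L_{d_i}$ to the $d_i$ sets $B_j$ that are red to $A_i$. Let $S$ consist of vertices of $L_r$, far apart, mapped bijectively onto $A_i^+\setminus A_i$. Assign all other vertices to $A_i$. Lemma \ref{fill} gives a red $C_n^k$. The bound for $B_j^+$ is symmetric.

\head{(b)} {\em $|C^+|\le h+\ell-1$ in type I, and $|C^+|\le\ell-1$ in type II.}

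In type I, the set $C$ contains a monochromatic $K_{2k}$, which by symmetry we may take to be blue. Suppose $|C^+|\ge h+\ell$. Assign $L_s$ to $A_s$ for $1\le s\le k$. Embed the $\ell$ edges of $L_r\cup L_0$ in the blue clique. Map further vertices of $L_r$, far apart from these edges and from each other, bijectively onto $C^+\setminus C$. Assign the rest of $L_r$ to $C$. Lemma \ref{fill} gives a blue $C_n^k$.

In type II, if $|C^+|\ge\ell$, assign $L_s$ to $A_s$ for $1\le s\le r$ and map $L_0$ into $C^+$. Again we get a blue $C_n^k$. In particular, type II requires $\ell\ge1$.

\head{(c)} {\em For $i\ne i'$ and $j\ne j'$, the set of $z\in Z_0$ with $i,i'\in I(z)$ and $j,j'\in J(z)$ contains no monochromatic $2K_k$.}

By symmetry, suppose it contains two disjoint red copies of $K_k$. Each has at least $3|A_i|/4$ common red neighbors in $A_i$, and similarly in $A_{i'}$. Let $S$ consist of two runs of $k$ consecutive vertices, mapped to these cliques, such that one of the two remaining arcs has $h$ vertices. There are no edges between the two arcs. Assign the arc with $h$ vertices to $A_{i'}$. In the other arc, assign the vertices of $L_1,\dots,L_{d_i}$ that have no neighbor in $S$ to the corresponding sets red to $A_i$, as in (a). Assign the rest to $A_i$; their number is $(r-d_i)(n-h)/r+O(1)<|A_i|$. Lemma \ref{fill} gives a red $C_n^k$.

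\medskip
By (a), the sets $A_i^+$ and $B_j^+$ have at most $(p+q)(n-1)-pqh$ vertices together. Adding (b), we get
\begin{equation}\label{count}
N\le\begin{cases}r^2h+(2r-1)(\ell-1)+|Z_0|&\mbox{in type I},\\
r^2h+(r+q+1)(\ell-1)+|Z_0|&\mbox{in type II}.\end{cases}
\end{equation}

\head{Proof of Theorem \ref{cyc}.} Any $R(K_k)+2k$ vertices contain three disjoint monochromatic copies of $K_k$, and hence a monochromatic $2K_k$. By (\ref{two}) and (c),
$$|Z_0|\le\binom r2^2\big(R(K_k)+2k\big)\le\tfrac34r^4R(K_k).$$
In either type, (\ref{count}) now gives
$$N\le rn+(r+1)\ell+|Z_0|<rn+r^2+\tfrac34r^4R(K_k)\le rn+r^4R(K_k).$$
So for $N=rn+r^4R(K_k)$, only finitely many $n$ admit a coloring with no monochromatic $C_n^k$. This proves the upper bound, and with it Theorem \ref{match}.

For the lower bound, note that $P_n^k\in tc(hK_r)$. The construction in the Introduction gives $R(P_n^k)\ge r^2h-2r+1+\rho_k\ge rn+\rho_k-(k+2)^2$. \qed

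\head{Proof of Theorem \ref{square}.} Now $r=3$, and all $d_i,e_j\le1$. We must show that $N\le9h-3$ if $\ell=0$, and $N\le9h+5\ell-4$ if $\ell\ge1$.

In type II we have $\ell\ge1$ and $3q=\sum d_i+\sum e_j\le3+q$, so $q\le1$. By (\ref{two}), $Z_0$ is empty, and (\ref{count}) gives $N\le9h+5\ell-5$.

In type I we have $\sum d_i+\sum e_j=4$, so all $d_i=e_j=1$, and (\ref{count}) reads
$$N\le9h+5\ell-5+|Z_0|.$$
Every $z\in Z_0$ has $I(z)=J(z)=\{1,2\}$. By (c), $Z_0$ contains no monochromatic $2K_2$. Since $R(2K_2)=5$ (see \cite{CL}), we have $|Z_0|\le4$.

Let $P$ be a single edge if $\ell\ge1$, and a path with two edges if $\ell=0$. The graph $C_n^2$ has a set $Y$ of $h+1$ vertices inducing $P$ together with isolated vertices. For $\ell\ge1$ take $L_3$ and one vertex of $L_0$. For $\ell=0$ take vertices with successive gaps $1,2,3,\dots,3$.

We claim that if $Z_0$ contains a red $P$, then $|A_i^+|\le n-h-2$ for both $i=1,2$. Otherwise, map the copy of $P$ in $Y$ onto the red copy, whose vertices have at least $5|A_i|/8$ common red neighbors in $A_i$. Assign the rest of $Y$ to the set $B_j$ red to $A_i$. Map vertices outside $Y$, far apart from $P$ and from each other, bijectively onto $A_i^+\setminus A_i$, and assign all others to $A_i$. Lemma \ref{fill} gives a red $C_n^2$, which proves the claim. In the same way, a blue $P$ in $Z_0$ improves (a) for $B_1^+$ and $B_2^+$. Thus the bound on $N$ drops by $2$ for each color in which $Z_0$ contains $P$.

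Let $\ell=0$. If $|Z_0|\ge3$, then $Z_0$ contains a monochromatic $P$. So in every case $N\le9h-5+2=9h-3$.

Let $\ell\ge1$. If $|Z_0|\in\{2,3\}$, the bound drops by at least $2$. If $|Z_0|=4$, then both colors occur in $Z_0$, and it drops by $4$. So in every case $N\le9h+5\ell-4$. \qed

\end{document}
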